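\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\title{Orbit closures with the monodromy of a family of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $\GL_2^+(\bR)$ orbit closure of rank at least four, in any genus, is a locus of covers of a stratum whenever its absolute tangent bundle has the monodromy of a family of smooth, generically non-hyperelliptic curves. This follows from a classification of the invariant correspondences between a non-hyperelliptic stratum of genus at least four and an arbitrary orbit closure.
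\end{abstract}

\maketitle

\section{Introduction}

By work of Eskin, Mirzakhani, Mohammadi and Filip \cite{EM,EMM,Fil}, the closure $\cM$ of a $\GL_2^+(\bR)$ orbit of translation surfaces is an algebraic variety cut out by real linear equations on periods. The image $p(T\cM)$ of its tangent bundle in absolute cohomology is a symplectic local system \cite{AEM}, and half its dimension is the rank of $\cM$.

Eskin--Filip--Wright \cite{EFW} proved that a stratum contains only finitely many orbit closures of rank at least two, and one would like to know what they are. Mirzakhani conjectured that in rank at least three they are all loci of covers of strata of Abelian or quadratic differentials. Rank two has exceptions, found in \cite{MMW,EMMW} and most recently in \cite{Lam}. The conjecture was proved by Mirzakhani--Wright \cite{MWfull} when the rank equals the genus $g$, and by Apisa--Wright \cite{AWhigh} when it is at least $g/2+1$. For surfaces of much larger genus than rank, the known results assume hyperellipticity or restrict the cylinders; see for example \cite{ApHyp,ApMin}.

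The algebraic hull cannot single out loci of covers, since by \cite{EFW} the hull of $p(T\cM)$ depends only on the rank. Here we show that the monodromy representation does single out the covers of non-hyperelliptic Abelian strata. Nothing is assumed about the genus, the zeros or the relative periods of the surfaces in $\cM$.

\head{Detailed statements.}
A finite cover of $\cM$ will mean a smooth connected variety that is a finite unramified cover of the normalization of $\cM$, in the orbifold sense.

\begin{thm}\label{T:curves}
Let $\cM$ be an affine invariant submanifold of rank $r\geq4$. The following are equivalent.
\begin{enumerate}
\item A finite cover of $\cM$ carries an algebraic family of smooth curves $Y$ of genus $r$, not all hyperelliptic, for which the local systems $H^1(Y,\bR)$ and $p(T\cM)$ are isomorphic.
\item $\cM$ is a locus of covers of a non-hyperelliptic component of a stratum of Abelian differentials in genus $r$.
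\end{enumerate}
When (1) holds, each surface in $\cM$ covers the corresponding curve $Y$.
\end{thm}

Condition (1) provides a map from the surface to the Jacobian of $Y$. A Jacobian contains curves of arbitrarily large genus, and the point is that none of them occurs except those coming from $Y$ itself. This is a consequence of the next result.

\begin{thm}\label{T:rigid}
Let $\cH$ be a non-hyperelliptic component of a stratum of Abelian differentials of genus at least $4$. Let $\cM$ be any affine invariant submanifold, possibly with marked points. Suppose that $\cN\subsetneq\cM\times\cH$ is an irreducible subvariety, invariant under the diagonal action, with dense image in each factor.

Then there is $\lambda\in\bR^\times$ such that every point $((X,\omega),(Y,\eta))$ of $\cN$ admits a holomorphic map $\pi:X\to Y$ with $\omega=\lambda\,\pi^*\eta$.
\end{thm}

For instance, every dominant equivariant morphism from an orbit closure to $\cH$ sends a surface to a rescaled quotient of itself.

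Subvarieties such as $\cN$ were studied by Chen--Wright \cite{CW}. They arise when a degenerating surface falls into pieces, and they are an obstacle to inductive approaches to the conjecture. The closest earlier result is due to Zhang \cite{Zh}, who classified such quasidiagonals when \emph{both} factors are strata or hyperelliptic loci. In Theorem \ref{T:rigid} one factor is unknown and has to be identified.

An invariant subvariety of disconnected surfaces is prime if it is not a product.

\begin{cor}\label{C:prime}
Suppose that in a prime invariant subvariety one connected component of the surface ranges over a locus of covers of $\cH$, with $\cH$ as above. Then all the components are translation covers of real multiples of one surface in $\cH$.
\end{cor}

These results fall short of Mirzakhani's conjecture, because we do not show that $p(T\cM)$ must come from a family of curves. Nor do we treat rank three, hyperelliptic families, or Prym varieties.

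\head{Methods.}
We work where $Y$ has one horizontal cylinder, and induct by collapsing horizontal saddle connections. Comparing two collapses is a form of the diamond technique of Apisa--Wright \cite{AWdiam}, which is also used in \cite{Zh}. The base case follows the height of a cylinder as zeros move into it, an idea related to the overcollapsing arguments of \cite{AWdiam,ApMin}. The deduction of Theorem \ref{T:curves} rests on the extremal property of Abelian Teichm\"uller disks found by Kra \cite{Kra}; compare \cite{McM}.

\head{Organization.}
Section \ref{S:back} collects background and constructs the one-cylinder diagrams we need. Section \ref{S:cells} sets up the induction. Section \ref{S:base} treats the base case, and Section \ref{S:ind} completes the proof of Theorem \ref{T:rigid}. Section \ref{S:curves} proves Theorem \ref{T:curves} and Corollary \ref{C:prime}.

\section{Background}\label{S:back}

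\subsection{Invariant subvarieties}
An invariant subvariety is an irreducible closed $\GL_2^+(\bR)$ invariant subvariety of a stratum of possibly disconnected surfaces. Each of its local branches is the complexification of a real subspace $T$ of relative cohomology. We regard saddle connections and closed curves as linear functionals on $T$. The following results will be used.

\begin{enumerate}
\item[(B1)] \cite{CW} An invariant subvariety is a product of prime ones. In a prime one, the absolute periods of any component locally determine those of the others.
\item[(B2)] \cite{MWbd,CW} Suppose a path in one branch degenerates by shrinking some edges of a polygonal presentation to zero. Then the limit, with nodes separated and marked, lies in an invariant subvariety with tangent space the annihilator in $T$ of these edges.
\item[(B3)] \cite{Wcyl,MWbd} Take all the cylinders in a given direction whose core curves $\gamma_i$ are proportional, as functionals on $T$, to a given one. If $h_i$ are their heights, then the dual class $\sum h_i\gamma_i^*$ lies in $T$.
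\item[(B4)] \cite{MWfull} An orbit closure of connected surfaces whose rank equals the genus is a component of a stratum, or consists of hyperelliptic curves.
\item[(B5)] \cite{ApMark} If an orbit closure of marked surfaces dominates a non-hyperelliptic component of a stratum, then the marked points vary freely and independently.
\item[(B6)] \cite{Mol,AWmark} If a connected translation surface is not a torus cover, then any two of its translation quotients have a common quotient, compatibly with the covering maps.
\end{enumerate}

A \emph{cover of scale} $\lambda\in\bR^\times$ is a holomorphic map $\pi:X\to Y$ with $\omega=\lambda\pi^*\eta$.

\begin{lem}\label{L:unique}
Suppose $Y$ is non-hyperelliptic of genus at least $3$, and integration of $\eta$ is injective on $H_1(Y,\bZ)$. Then a connected $(X,\omega)$ admits at most one cover to $(Y,\eta)$, even if the scale is allowed to vary.
\end{lem}

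\begin{proof}
The assumption on periods shows that $X$ is not a torus cover, and that no multiple of $(Y,\eta)$ covers a surface of smaller genus. By (B6), two covers differ by an automorphism of $Y$ that multiplies $\eta$ by a real number, necessarily $\pm1$. This automorphism acts by $\pm1$ on $H_1(Y,\bZ)$, so it is the identity.
\end{proof}

Over a family of pairs $(X,Y)$ with $Y$ of genus at least two, the nonconstant maps $X\to Y$ form a space that is finite over the base. So the existence of a cover of scale $\lambda$ is a Zariski closed condition. If a cover exists everywhere on a smooth branch and is generically unique, then it can be chosen to vary continuously on that branch.

\subsection{One-cylinder diagrams}
A \emph{diagram} is a finite set of \emph{letters} with two cyclic orders. It describes a surface with one horizontal cylinder: the letters are the horizontal saddle connections, listed from left to right along the top and along the bottom. The letters and one saddle connection across the cylinder are period coordinates. A \emph{corner} is a gap between consecutive letters in one of the orders. Two letters are \emph{adjacent} if they are consecutive in at least one order. A vertex has angle $2\pi$, and is called \emph{regular}, exactly when the letter ending there has the same successor in both orders.

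Call a diagram non-hyperelliptic if the curve given by generic lengths is so. A diagram with one vertex and genus at least $2$ is hyperelliptic exactly when the two orders are opposite. Deleting letters is a degeneration, so a diagram that contains a non-hyperelliptic one is non-hyperelliptic.

For $t\in\{2,3\}$ let $\Delta_t$ be the diagram with letters $\bZ/7$, in which $A$ is followed by $A+1$ on the top and by $A+t$ on the bottom. It has one vertex, since $t-1$ generates $\bZ/7$.

\begin{lem}\label{L:diagrams}
Let $\cH$ be a non-hyperelliptic component of genus $g\geq4$.
\begin{enumerate}
\item[(i)] $\cH$ has a diagram containing $\Delta_2$ or $\Delta_3$. If $\cH\subset\cH(6)$, the diagram is $\Delta_2$ or $\Delta_3$ itself.
\item[(ii)] A diagram as in (i) stays non-hyperelliptic when any one letter is deleted.
\item[(iii)] For a diagram as in (i), or any diagram with one vertex, no hyperplane of lengths meeting the positive orthant lies in an invariant hypersurface of $\cH$.
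\item[(iv)] If $\cH\not\subset\cH(6)$, then $\cH$ has a diagram as in (iii) with two non-adjacent letters $S,S'$ as follows. Deleting either one gives a non-hyperelliptic diagram of genus at least $4$ without regular vertices. Deleting both gives a non-hyperelliptic diagram.
\end{enumerate}
\end{lem}

\begin{proof}
We use the classification of components in \cite{KZ}. Present the cylinder as a parallelogram. Let $\ell$ be its core, and let $D_A$ be the closed geodesic joining the midpoints of the two copies of $A$. Modulo $2$ we have $\ell\cdot D_A=1$, and $D_A\cdot D_B=1$ exactly when $A,B$ appear in different orders on the two sides. The diagram has one vertex exactly when this intersection matrix is nondegenerate. In that case the spin form $q$ takes the value $1$ on all these curves.

For $\Delta_t$ put $D=\sum D_A$. The Arf invariant of $q$ on $\spn(\ell,D)$ is one plus the number of inversions. The shift $A\mapsto A+1$ induces an isometry of order $7$, with no nonzero fixed vector, on the six-dimensional complement. So there $q$ takes the value $1$ on $28$ rather than $36$ vectors, and its Arf invariant is $0$. Multiplication by $2$ is an even permutation of $\bZ/7$ and multiplication by $3$ is odd. Thus $\Delta_2$ and $\Delta_3$ represent the two non-hyperelliptic components of $\cH(6)$.

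In a diagram with one vertex, insert new letters $B_1\cdots B_{2k}$ after $A$ on the top, and $B_{2k}\cdots B_1$ after $A$ on the bottom. The classes $D_{B_j}+D_A$ are orthogonal to the old ones, and span a nondegenerate quadratic space depending only on $k$. So the new diagram has one vertex, the genus grows by $k$, and the parity changes by an amount depending only on $k$. This gives (i) for minimal strata.

The other non-hyperelliptic components are reached by splitting vertices. To split off a zero $z$ of order $k$, choose $2k+1$ consecutive half-edges at a vertex, the first and last incoming, and move them to the initial point of a new letter. This proves (i).

For (ii), restrict $\Delta_2$ to $\{0,1,2,3,4\}$ and $\Delta_3$ to $\{0,1,2,3,5\}$. The bottom orders are $(0\,2\,4\,1\,3)$ and $(0\,3\,2\,5\,1)$. Both diagrams have one vertex and are non-hyperelliptic, and a translate of either set avoids any given letter.

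For (iii), an invariant hypersurface has full rank, because $p(T\cM)$ always has even dimension. This is impossible in a minimal stratum, and otherwise the hypersurface is hyperelliptic by (B4). At a generic point of a hyperplane at most one pair of letters have equal length. So the involution would fix all but two letters, and five letters of $\Delta_t$ would appear in opposite orders. Reading these five along the bottom then goes four times around the top. But reading all of $\Delta_t$ goes around only $t\leq3$ times.

For (iv), suppose first that there is one zero, so that $g\geq5$. Both parities occur among one-vertex diagrams of genus $g-2\geq 3$. Insert a block $B_1B_2B_3B_4$ into one of the right parity, and take $S=B_1$, $S'=B_3$.

If there are several zeros, use the diagram from (i). Let $S$ be the letter created by the last splitting, with $z$ the smaller of the two resulting zeros. Before that splitting, fix a letter $S'$ leaving the vertex. Its initial half-edge can be placed second or second to last among the $2k+1$ chosen ones. These two choices overlap only in that half-edge and its two neighbors. No letter follows itself, so for one of the choices $S'$ does not end at $z$. Now $S$ and $S'$ both run from $z$ to other zeros, so they are not adjacent. Deleting either merges two zeros, and deleting both is covered by (ii).
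\end{proof}

\section{Cells}\label{S:cells}

\subsection{Setup}
Let $\cN$ be as in Theorem \ref{T:rigid}. Until the end of Section \ref{S:ind} we assume the theorem for all such varieties of smaller dimension, with any $\cM$ and $\cH$.

The variety $\cN$ is prime. Let $R\subset T$ be the kernel of the projection to the relative cohomology of $Y$. By (B1), elements of $R$ vanish on closed curves in $X$.

On a horizontally periodic pair $(X,Y)$, an \emph{edge} is a horizontal saddle connection of $X$, and a \emph{side} is the top or bottom of a horizontal cylinder. We reserve the word letter for $Y$. Let $\sigma\in T$ be the imaginary part of the periods, and $\ell$ the sum of the letters.

\begin{lem}\label{L:cell}
Every diagram of $\cH$ is the diagram of $Y$ for some horizontally periodic $(X,Y)\in\cN$ with the following properties. All horizontal core curves are proportional to $\ell$ on $T$, and only multiples of $\sigma$ annihilate all edges and letters.
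\end{lem}

\begin{proof}
Surfaces with the given diagram are Zariski dense in $\cH$, so one of them occurs as $Y$. Its horocycle orbit is compact. By \cite{SW} the horocycle orbit closure of $X$ contains a horizontally periodic surface, so we may take $X$ periodic. A core curve not proportional to $\ell$ would give, by (B3), an element of $R$ with nonzero absolute periods.

Now choose such a pair with as few cylinders as possible. If the last assertion fails, there is $0\neq v=\sum v_i\gamma_i^*\in R$. It is the coboundary of a function on the vertices, so some $v_i$ is negative. Deform in the direction $\sqrt{-1}\,v$ until some heights first vanish. The function decreases across each collapsing cylinder, so a vertical segment in their union crosses each at most once. Real multiples of $v$ shear these cylinders uniformly, so we can first arrange that their closure has no vertical saddle connection. The limit then lies in $\cN$, has the same $Y$, and has fewer cylinders.
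\end{proof}

Normalize the cylinder of $Y$ to have height $1$, and let $C_i$ be the cylinders of $X$, with heights $h_i$. The \emph{cell} is the polyhedral cone
\[
\Lambda=\{x\in T:\ x \text{ is positive on all edges and letters}\}.
\]
Each $x\in\Lambda$ gives a point of $\cN$ with periods $x+\sqrt{-1}\,\sigma$. Open subsets of $\Lambda$ are Zariski dense in $\cN$. So it suffices to construct covers of a fixed scale over a nonempty open subset of $\Lambda$.

\subsection{Faces}
Faces of $\Lambda$ of codimension one and two are called facets and ridges. Every edge or letter is at most a fixed multiple of $\ell$ on $\Lambda$, so $\ell$ is positive in the interior of such a face $F$. There we obtain degenerate pairs $(X_F,Y_F)$ with the same cylinders, where $Y_F$ is connected but $X_F$ need not be. By (B2) they lie in an invariant subvariety with tangent space $T_F=\spn F$. This subvariety is prime, since the restriction of $\sigma$ to a proper factor would contradict Lemma \ref{L:cell}.

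Call $F$ \emph{good} if $Y_F$ has no regular vertices and ranges over a dense subset of a non-hyperelliptic component of genus at least $4$.

\begin{lem}\label{L:good}
On a good face $F$, each component of $X_F$ covers $Y_F$, with constant scale and continuously in $x$. Each $C_i$ maps onto the cylinder of $Y_F$, with scale $\pm h_i$, and each edge of $X_F$ maps into a single letter.

At a generic point of $F$, the images of the vertices cut the letters into \emph{segments} whose lengths are linearly independent functionals on $T_F$. If $T_F$ injects into the relative cohomology of $Y_F$, the segments are the letters.
\end{lem}

\begin{proof}
The covers exist by (B1) and induction. Continuity follows from Lemma \ref{L:unique} and the remark after it. Mark on $Y_F$ the images of all vertices of all components. By (B5), $T_F$ surjects onto the relative cohomology of this marked surface. It also injects, since those periods determine the periods of $X_F$.

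A marked point inside the cylinder would give a second independent vector annihilating all edges and letters. So all marked points lie on the letters. The remaining claims follow, because every preimage of a zero of $Y_F$ is a vertex of $X_F$.
\end{proof}

\begin{lem}\label{L:simplex}
Suppose $R=0$ and the diagram is as in Lemma \ref{L:diagrams}(iii). Then every edge is a nonnegative combination of letters, and the facets of $\Lambda$ are given by the vanishing of the letters.
\end{lem}

\begin{proof}
Edges annihilate $\sigma$, so they are combinations of letters. On any other facet $Y$ would not degenerate, and by (B2) it would range over an invariant hypersurface.
\end{proof}

\subsection{Turning around a facet}\label{SS:turn}
Let $\{S=0\}$ be a facet, and call the edges proportional to $S$ the $S$-edges. A \emph{block} is a maximal string of consecutive $S$-edges on a side. Take $x_0$ in the interior of the facet and $v\in T$ with $S(v)=1$. For small $\varepsilon>0$ consider the path
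\[
x_0+\varepsilon e^{-\sqrt{-1}\,\theta}v+\sqrt{-1}\,\sigma,\qquad 0\leq\theta\leq\pi.
\]
It rotates a small neighborhood of the $S$-edges clockwise and distorts the rest of the surface slightly. It ends in a new cell with the same cylinders and the same facet, on which $-S$ is positive.

Let $s$ be any other edge. A block that follows $s$ on a top side swings underneath $s$ and comes to rest on its right end. A block that precedes $s$ on a bottom side swings over $s$ and comes to rest on its left end. This has two consequences.
\begin{enumerate}
\item[(T1)] The edge $s$ is replaced by an edge whose functional is the sum of $s$ and these (at most two) blocks.
\item[(T2)] A block following $s$ on a top side gives a block following the new edge on a bottom side. A block preceding $s$ on a bottom side gives a block preceding the new edge on a top side.
\end{enumerate}
The same rules apply to $Y$ if $S$ is a letter.

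\section{The base case}\label{S:base}

\begin{prop}\label{P:base}
Theorem \ref{T:rigid} holds if $\cH\subset\cH(6)$ and $R=0$.
\end{prop}

\begin{proof}
Use the diagram $\Delta_t$, and identify $T$ with $H^1(Y,\bR)$. Since letters are labeled by $\bZ/7$, we write $e_A$ for the functional of the letter $A$.

\head{Heights.}
For $y\in T$ with $\ell(y)=0$, let $H_i(y)$ be the minimum of $y$ over the saddle connections crossing $C_i$ from bottom to top. Define $H(y)$ in the same way on $Y$. These functions are concave and piecewise linear. After adding $\sqrt{-1}\,\varepsilon y$ to the periods, the cylinders have heights $h_i+\varepsilon H_i(y)$ and $1+\varepsilon H(y)$.

On the perturbed pair, the vector given by (B3) for $\ell$ is a multiple of $\sigma$, because this is so on $Y$. Evaluating it on saddle connections across the cylinders shows that the ratios of heights are unchanged. Therefore
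\begin{equation}\label{E:height}
H_i=h_iH.
\end{equation}

\head{Edges.}
Fix a letter $A$. Let $K_A$ be the cone of those $y$ with $\ell(y)=e_A(y)=0$ whose partial sums, starting from $A$, are nonnegative along the top of $Y$ and nonpositive along the bottom. On $K_A$ we have $D_A(y)=H(y)$.

This cone has interior in $\{\ell=e_A=0\}$. Indeed, following Veech \cite{Ve}, let $e_B(y)$ be the bottom position of $B$ minus its top position, both counted from $A$. All the nontrivial inequalities are then strict, because $\{1,\dots,k\}\neq\{t,\dots,kt\}$ in $\bZ/7$ for $1\leq k\leq5$, as one sees by summing.

Shear so that $D_A$ is vertical. By (B3), the vertical cylinders with core proportional to $D_A$ give a vector $v_A\in T$. Its value on a letter or edge is the length of the part that they cover. On $Y$ they cover $A$ and no other letter. So on $X$ they cross every edge whose $e_A$-coefficient is nonzero, they completely cover the edges proportional to $e_A$, and they miss those with coefficient zero.

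Let $\beta\subset X$ be a closed leaf of one of these cylinders, passing through $C_{i_1},\dots,C_{i_n}$. Evaluating on $\sigma$ gives $\beta=(\sum h_{i_j})D_A$ on $T$. Hence by \eqref{E:height},
\[
\beta(y)=\textstyle\sum_j H_{i_j}(y)\qquad\text{for } y\in K_A.
\]
Interpolate $y$ linearly along edges. The contribution of the $j$-th passage to $\beta(y)$ is then at least $H_{i_j}(y)$, so equality holds for each $j$. We conclude:

\smallskip
$(*)$ \emph{For $y\in K_A$, the primitive of $y$ along a top side is minimal at both ends of every edge with nonzero $e_A$-coefficient. Along a bottom side it is maximal there.}
\smallskip

In particular such an edge lies in $\spn(e_A,\ell)$, and so does the path along a side between two such edges. This holds for every $A$, so each edge is proportional to a letter or to $\ell$.

\head{Sides.}
Consider a side containing an edge proportional to a letter. Its total is proportional to $\ell$, so all letters occur. It has no edge proportional to $\ell$. Otherwise such an edge would be followed by $A$-edges, and the path from it to the next edge of a different letter $B$ would not lie in $\spn(e_B,\ell)$.

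Group consecutive edges of the same letter into \emph{runs}. The path between consecutive $A$-runs is a multiple of $\ell-e_A$, so it contains every other letter. Thus the runs of any two letters alternate. It follows that the side repeats one cyclic order of the seven letters, and that there is $c>0$ such that each $A$-run on it has functional $c\,e_A$.

Let $B$ follow $A$ in this order. Then $H_i$ is not differentiable on an open subset of the hyperplane $e_A+e_B=0$. The function $H$ bends only along hyperplanes where the sum of an interval of the top or bottom of $Y$ vanishes. By \eqref{E:height}, $\{A,B\}$ is such an interval, so $B-A\in\{\pm1,\pm t\}$.

Now apply $(*)$ in the interior of $K_A$. On a top side it gives $B-A\in\{1,-t\}$, and on a bottom side $B-A\in\{t,-1\}$. The seven steps sum to zero in $\bZ/7$ and $1+t\neq0$, so on each side the step is constant.

The function $H$ bends along both $e_0+e_1=0$ and $e_0+e_t=0$. A side contributes a bend along the first exactly when its step is $\pm1$, and along the second exactly when its step is $\pm t$. The size of this bend is $c$ times that for $H$. A side made of edges proportional to $\ell$ contributes none. So by \eqref{E:height} the top and bottom steps of $C_i$ are either $(1,t)$ or $(-t,-1)$, and $c=h_i$ on both sides. Put $\lambda_i=h_i$ in the first case and $\lambda_i=-h_i$ in the second.

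When $D_A$ is vertical, the $A$-runs on the top of $C_i$ lie exactly above those on the bottom, by the description of $v_A$. Hence $C_i$ maps to the cylinder of $Y$ with scale $\lambda_i$, taking each $A$-run onto $A$.

\head{Gluings.}
Turn around the facet $e_S=0$. By (T1), the new letters of $Y$ include $-e_S$, and $e_A+e_S$ for $A=S-1$ and $A=S+t$. For either of these $A$, an edge $a\,e_A$ of $X$ becomes
\[
a\,e_A+b\,e_S=a(e_A+e_S)+(a-b)(-e_S),
\]
where $b\,e_S$ is the sum of the blocks in (T1). Lemma \ref{L:simplex} applies to the new cell, and gives $b\leq a$.

Every $A$-run on the top of $C_i$ is followed by an $S$-run with $S=A+1$ or $S=A-t$, and every $A$-run on the bottom is preceded by one. So the corresponding end edge has $a\geq h_i$, and the run is a single edge. Consequently cylinders that share an edge have equal heights.

If two such cylinders had opposite signs, the same $S$ would occur on both sides of the edge, giving $b=2a$. So $\lambda_i$ is constant on the connected surface $X$, and the maps on the cylinders glue to a cover.
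\end{proof}

\section{The induction}\label{S:ind}

\subsection{Two adjacent facets}\label{SS:two}
Suppose $F=\{S=0\}$ and $F'=\{S'=0\}$ are good facets meeting in a ridge $E$, and that $Y_E$ ranges over all lengths of a non-hyperelliptic diagram. We work near a generic point of $E$. There $\Lambda=\{S>0,\ S'>0\}$, and each point of $\Lambda$ is the average of nearby points of $F$ and $F'$.

The covers on $F$ and on $F'$ both extend to $E$. By Lemma \ref{L:unique} they agree there. In particular they give $C_i$ the same scale. Every edge of $X$ survives on $F$ or on $F'$, so this scale is independent of $i$. Replacing $\omega$ by a real multiple, we assume that it equals $1$.

Lift the maps from $C_i$ to the cylinder of $Y$ to universal covers, compatibly on $E$. The horizontal position of the image of a vertex is a linear functional on $T_F$ and on $T_{F'}$, and the two agree on $T_E$. They therefore have a common linear extension to $T$. This defines maps from all the $C_i$ to the cylinder of $Y$ at each point of $\Lambda$. It remains to decide whether they glue.

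Let $s$ be an edge. On a facet where it survives, it maps into a letter $A$. Let $a^+(s),a^-(s)\in T^*$ be the positions of the left end of $s$ relative to the left end of $A$, measured along the top and along the bottom. The maps glue along $s$ provided
\begin{equation}\label{E:glue}
a^+(s)=a^-(s),\qquad 0\leq a^+(s)\leq A-s.
\end{equation}
If this holds on both facets near our point of $E$, then it holds in $\Lambda$ nearby. This is the case for every edge that survives on $E$, since the letter is then the same on both facets. Only the edges that vanish on $E$ need attention.

\subsection{The case $R=0$}

\begin{prop}\label{P:R0}
Theorem \ref{T:rigid} holds if $R=0$.
\end{prop}

\begin{proof}
By Proposition \ref{P:base} we may take a diagram and letters $S,S'$ as in Lemma \ref{L:diagrams}(iv). By Lemma \ref{L:simplex} they define facets as in \S\ref{SS:two}. On both facets the segments are the letters.

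Let $s$ vanish on $E$ and survive on, say, $F'$. On $F'$ it maps onto the letter $S$. So on $E$ its two sides map to the two corners left by deleting $S$. Since $S'$ is not adjacent to $S$, each of these comes from a single corner of $Y_F$. On $F$ all vertices map to corners, so both ends of $s$ map to those of $S$. Thus $a^\pm(s)=0$ and $s=S$ on both facets, and \eqref{E:glue} holds.
\end{proof}

\subsection{The case $R\neq0$}
Fix a diagram as in Lemma \ref{L:diagrams}(i). Call a facet $\{S=0\}$ \emph{relative} if $S$ is nonzero on $R$. On such a facet $Y$ does not degenerate and its periods are unconstrained, so the facet is good.

A nonzero element of $R$ is nonzero on some edge, and its sum along each side is zero. So the fibers of $\Lambda$ over the periods of $Y$ are bounded polytopes of dimension $\dim R$. In particular relative facets exist.

\begin{lem}\label{L:adjacent}
Every relative facet $F$ has an adjacent relative facet $F'$ as in \S\ref{SS:two}. If $\dim R\geq2$, there are at least two, and $Y$ does not degenerate on the corresponding ridges. If $\dim R=1$, exactly one letter vanishes on the ridge.
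\end{lem}

\begin{proof}
For $\dim R\geq2$, take the neighbors of $F$ in a generic fiber.

For $\dim R=1$, choose a relative facet $F'$ such that $S'$ and $S$ have opposite signs on $R$. By Lemma \ref{L:good}, on both $F$ and $F'$ all surviving edges are proportional to letters. So $F$ consists of all points of $T_F$ at which the letters are nonnegative. Also an $S$-edge is proportional on $F'$ to some letter $B$, so $S+cS'=c'B$ with $c,c'>0$. Thus $F\cap F'$ is the part of $F$ where $B=0$, which is a ridge. It is non-hyperelliptic by Lemma \ref{L:diagrams}(ii).
\end{proof}

\begin{lem}\label{L:corner}
On a relative facet $F=\{S=0\}$, all the $S$-edges map to a single point of the top boundary circle of the cylinder of $Y$, and to a single point of the bottom circle.
\end{lem}

\begin{proof}
Take $F'$ as in Lemma \ref{L:adjacent}. On $F'$, near $E$, the $S$-edges map to unions of segments that vanish on $E$. By independence there is only one such segment. So the top positions of two $S$-edges differ on $T$ by $n\ell+cS'$, with $n\in\bZ$ and $c\in\bR$, and likewise for the bottom. We must show that $c=0$.

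Suppose $\dim R\geq2$. A second neighbor $\{S''=0\}$ gives $n\ell+cS'=n'\ell+c'S''$ on $T_F$. On the ridge $\{S=S''=0\}$, which is good, the $S'$-edges survive and map into single letters. So $S'$ and $\ell$ are independent there, and $c=0$.

Suppose $\dim R=1$. On $F$ all vertices map to corners of $Y$. What we have shown is that two distinct corners in the same order that both receive blocks must be the two ends of a letter. This remains true after turning around $F$ in the direction $v\in R$, which changes neither $Y$ nor the cover on $F$.

Assume that $B$ follows $A$ on the top, and that the top corners after $A$ and after $B$ both receive blocks. After one turn, by (T2), the bottom corners after $A$ and after $B$ both receive blocks. So $A$ and $B$ are consecutive on the bottom. As $Y$ has no regular vertex, the bottom reads $BAC$ for some letter $C$, and these are the corners before $A$ and before $C$.

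After a second turn, the top corners before $A$ and before $C$ receive blocks. By the same argument the top reads $DCA$ for some $D$. We are back in the initial situation, with $(D,C)$ in place of $(A,B)$. Continuing, we find that the two orders are opposite, so the diagram is hyperelliptic. This is a contradiction. The argument starting from the bottom is the same.
\end{proof}

\begin{prop}\label{P:R}
Theorem \ref{T:rigid} holds if $R\neq0$.
\end{prop}

\begin{proof}
Take $F,F'$ as in Lemma \ref{L:adjacent}. We verify \eqref{E:glue} for the edges that vanish on $E$.

First let such an edge survive on both facets. We claim that it maps into the same letter on both. If $\dim R=1$, this is the letter that vanishes on $E$. If $\dim R\geq2$, two different letters would have to follow one another, in the same order, on both the top and the bottom. This would give a regular vertex. So the claim holds, and with it \eqref{E:glue}.

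The remaining edges are the $S$-edges and the $S'$-edges. Put $\delta(s)=a^+(s)-a^-(s)$. For an $S$-edge, $\delta$ vanishes on $F'$, and by Lemma \ref{L:corner} its restriction to $F$ does not depend on the edge. So there are constants $c,c'$ such that $\delta=cS'$ on all $S$-edges and $\delta=c'S$ on all $S'$-edges. On every other edge $\delta=0$.

Consider the directed graph whose vertices are the $C_i$, with an arrow crossing each edge upward. A directed cycle gives a closed curve on $X$. Its period differs from that of a closed curve on $Y$ by the sum of $\delta$ over the edges crossed. Both periods vanish on $R$, so this sum does too.

The edge lengths form a circulation on the graph, hence a linear combination of directed cycles. For all $x\in\Lambda$ we get
\[
N\,S(x)\,c\,S'|_R+N'\,S'(x)\,c'\,S|_R=0,
\]
where $NS$ and $N'S'$ are the total lengths of the $S$-edges and the $S'$-edges. Here $N,N'>0$, both $S$ and $S'$ are nonzero on $R$, and $S(x),S'(x)$ vary independently. Therefore $c=c'=0$.

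It remains to check the inequalities in \eqref{E:glue}, say for an $S$-edge $s$ with letter $A$. They hold on $F'$. If $a^\pm(s)<0$ on $F$ arbitrarily near $E$, then $a^\pm(s)$ vanishes on $E$. On both the top and the bottom of $Y_F$, the path from the image of $s$ to the left end of $A$ then consists of segments that vanish on $E$. There is only one such segment, so it precedes $A$ on both sides, and $A$ starts at a regular vertex. This is impossible. The right end of $A$ is handled in the same way.
\end{proof}

Propositions \ref{P:R0} and \ref{P:R} complete the induction, and prove Theorem \ref{T:rigid}.

\section{Families of curves}\label{S:curves}

\begin{proof}[Proof of Theorem \ref{T:curves}]
If (2) holds, the quotient curves form a family over a finite cover of $\cM$, and pullback identifies their cohomology with $p(T\cM)$.

Assume (1), and let $\phi:p(T\cM)\to H^1(Y,\bR)$ be an isomorphism. Both sides are polarized variations of Hodge structure of weight one \cite{Fil}. The monodromy of $p(T\cM)$ is Zariski dense in the symplectic group \cite{FilZero,EFW}, so the flat homomorphisms between them form a line. By the theorem of the fixed part \cite{Sch} this line is a real Hodge structure of weight zero, hence of type $(0,0)$. So $\phi[\omega]$ is the class of a holomorphic form $\eta$ on $Y$. It depends algebraically on the point, since both connections have regular singularities \cite{De}.

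We check that $(X,\omega)\mapsto(Y,\eta)$ is equivariant. Parametrize the Teichm\"uller disk of $(X,\omega)$ by the classes $[\omega]+u[\bar\omega]$, $|u|<1$. This gives a holomorphic disk $u\mapsto Y_u$ in Teichm\"uller space. Since $\phi$ is real and flat, $Y_u$ has a holomorphic form $\eta_u$ of class $[\eta]+u[\bar\eta]$.

By Royden's theorem \cite{Roy}, the derivative of the disk at $0$ is represented by a Beltrami differential $\mu$ with $\|\mu\|_\infty\leq1$. Differentiating $\int\eta\wedge\eta_u$ at $u=0$ gives
\[
\int_Y\eta\wedge\mu\eta=\int_Y\eta\wedge\bar\eta .
\]
This forces $\mu=\bar\eta/\eta$, so the disk is isometric at $0$. By \cite{EKK} it is the Teichm\"uller disk of $\eta^2$, and so $\eta_u$ is the corresponding affine deformation of $\eta$. When $\omega$ is multiplied by a complex scalar, $Y$ is constant because Teichm\"uller space is bounded, and $\eta$ is multiplied by the same scalar. This proves equivariance.

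Restrict to the open set where $\eta$ has its generic orders of zeros. The closure of the set of pairs $((X,\omega),(Y,\eta))$ is an invariant subvariety $\cN$. It is not a product, since $[\omega]$ determines $[\eta]$. Its second projection has rank equal to its genus $r$, so by (B4) it is dense in a non-hyperelliptic component. Theorem \ref{T:rigid} now shows that $(X,\omega)$ is a translation cover of $(Y,\lambda\eta)$. By (B5), the branch values other than zeros of $\eta$ vary freely.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:prime}]
Let $Y\in\cH$ be the quotient of the given component, and let $X$ be any other component. By (B1) the absolute periods of $X$ and $Y$ determine each other. So the closure of the set of pairs $(X,Y)$ is not a product, and Theorem \ref{T:rigid} applies.
\end{proof}

\end{document}
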